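\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathbb D}
\newcommand{\ep}{\varepsilon}
\newcommand{\calb}{\mathcal B}
\newcommand{\calf}{\mathcal F}
\newcommand{\call}{\mathcal L}
\newcommand{\calo}{\mathcal O}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Conv}{Conv}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\wid}{width}

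\title[Gromov widths of irregular and almost homogeneous manifolds]
{Gromov widths of irregular and almost homogeneous projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14C20, 14M17, 53D05}
\keywords{Gromov width, Seshadri constant, Albanese map, Almost homogeneous variety}

\begin{document}

\begin{abstract}
We prove a lower bound for the Gromov width of an arbitrary polarized manifold
which involves only its volume and the degrees of its subvarieties of irregularity zero.
For all almost homogeneous projective manifolds and all projective manifolds of maximal Albanese dimension,
we deduce that the volume and the rational curves determine the Gromov width
up to a factor depending only on the dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,L)$ be an \emph{$\R$-polarized manifold} of dimension $n$, that is,
a smooth complex projective variety with an ample $\R$-divisor,
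and let $\omega_L$ be a K\"ahler form in $c_1(L)$.
The \emph{Gromov width} $w_G(X,\omega_L)$ is the supremum of the capacities $\pi r^2$
of the standard balls of radius $r$ in $\R^{2n}$ which embed symplectically into $X$.

Two obstructions to such embeddings are classical. One is the volume.
The other is the least degree $\ell(X,L)$ of a rational curve through a very general point,
where $\ell(X,L)=\infty$ if $X$ is not uniruled.
By the work of Gromov, Koll\'ar and Ruan (see \cite[Theorem 1.1]{BC}), they give
\begin{equation}\label{eq_upper}
w_G(X,\omega_L)\leq \min\{\ell(X,L),\ (L^n)^{1/n}\}.
\end{equation}
The standard lower bound, due to McDuff and Polterovich \cite{MP}, is the \emph{Seshadri constant}
$\ep(X,L)=\inf_{\Gamma\ni x}(L\cdot \Gamma)/\mult_x\Gamma$,
where $x$ is a very general point and $\Gamma$ runs over curves.
Write $\deg_LZ=(L^{\dim Z}\cdot Z)$.
By Ein, K\"uchle and Lazarsfeld \cite{EKL}, $\ep(X,L)$ agrees up to a factor $n$ with
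\begin{equation}\label{eq_EKL}
\inf_Z\ (\deg_LZ)^{1/\dim Z},
\end{equation}
where $Z$ runs over \emph{all} positive-dimensional subvarieties through $x$.

For a toric manifold, $\ell(X,L)$ is the lattice width of the moment polytope,
and $\ell(X,L)/n\leq\ep(X,L)$ by Ambro and Ito \cite{AI} (see also \cite{AHN}).
So \eqref{eq_upper} is sharp up to a factor $n$ in this case.
Ito \cite{It26} has recently shown that $\ep$, $w_G$ and $\ell$ are all equal when the polytope is a generalized permutohedron.
The Gromov width is also known for flag manifolds \cite{FLP} and Bott--Samelson varieties \cite{BC2}.
In general, however, the ratio between \eqref{eq_upper} and \eqref{eq_EKL} is unbounded even on a fixed manifold.
This raises the question of which subvarieties in \eqref{eq_EKL} really obstruct symplectic embeddings.

We show that the irregular ones do not.
A projective variety is called \emph{regular} if a resolution of it has no nonzero holomorphic $1$-form,
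and \emph{irregular} otherwise.
Let $\D(a)\subset\R^2$ be the open disc of area $a$.
Our main result is the following.

\begin{thm}\label{thm_main}
For each $n$ there is a constant $C_n$ with the following property.
Let $(X,L)$ be an $\R$-polarized manifold of dimension $n$ and let $c>0$.
Assume that $\deg_LZ\geq c^{\dim Z}$ for every regular subvariety $Z\subset X$ through a very general point.
Then
\[
w_G(X,\omega_L)\geq C_n^{-1}\min\{c,\ (L^n)^{1/n}\}.
\]
More precisely, if $\min_i a_i\leq c$ and $a_1\cdots a_n\leq L^n$,
then $\D(a_1)\times\dots\times\D(a_n)$ embeds symplectically into $(U,C_n\omega_L)$
for every nonempty Zariski open set $U\subset X$.
\end{thm}

To control the regular subvarieties, we extend the inequality of Ambro and Ito
from tori to all linear algebraic groups.
A variety is \emph{almost homogeneous} if a connected algebraic group acts on it with a dense orbit.
From now on, $C_n$ denotes a constant depending only on $n$, whose value may change between statements.

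\begin{thm}\label{thm_flatness}
Let $(X,L)$ be an $\R$-polarized manifold of dimension $n\geq1$.
If $X$ is almost homogeneous under a linear algebraic group, or if $X$ is Fano, then
\[
C_n^{-1}\,\ell(X,L)\leq\ep(X,L)\leq w_G(X,\omega_L)\leq\ell(X,L).
\]
\end{thm}

Together, the two theorems show that \eqref{eq_upper} is sharp up to a dimensional constant
for a large class of manifolds and for all their polarizations.

\begin{cor}\label{cor_formula}
Let $(X,L)$ be an $\R$-polarized manifold of dimension $n\geq1$.
Assume that the components of a general fiber of the Albanese map of $X$
have dimension at most one, or are Fano, or are almost homogeneous under a linear algebraic group.
Then
\begin{equation}\label{eq_formula}
C_n^{-1}\min\{\ell(X,L),(L^n)^{1/n}\}\leq w_G(X,\omega_L)\leq\min\{\ell(X,L),(L^n)^{1/n}\}.
\end{equation}
In particular, \eqref{eq_formula} holds if $X$ is almost homogeneous or has maximal Albanese dimension.
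\end{cor}

Thus one ball fills a fraction of the volume, depending only on $n$,
of every polarized manifold of maximal Albanese dimension.
We can also decide for which of these manifolds Gromov's non-squeezing theorem has an analogue.

\begin{cor}\label{cor_squeezing}
For $(X,L)$ as in Corollary \ref{cor_formula}, we have
\[
C_n^{-1}\,\ell(X,L)\leq w_G\big((X,\omega_L)\times\R^2\big)\leq\ell(X,L).
\]
In particular, $X\times\R^2$ contains arbitrarily large balls if and only if $X$ is not uniruled.
\end{cor}

When $X$ is a curve of positive genus, Corollary \ref{cor_squeezing} is due to Polterovich and Guth \cite{Gu}.
Theorem \ref{thm_main} may be viewed as a version for projective manifolds of Guth's theorem on polydiscs,
which we use in the proof.
Exact values beyond the Seshadri constant are known for many four-manifolds by Seiberg--Witten theory \cite{Bi}.
They are also known for tori and hyperk\"ahler manifolds \cite{LMS,EV},
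where subvarieties are removed by deforming the complex structure.
We borrow this last idea, but $X$ itself may be rigid.
We therefore degenerate $X$ to a product first, and then deform the product by a flat line bundle.

We do not compute the constants $C_n$, and we obtain no new exact values of Gromov widths.
We also do not know whether \eqref{eq_formula} holds for every polarized manifold.
By Theorem \ref{thm_main}, it can fail only because of regular subvarieties of dimension between $2$ and $n-1$.

\vspace{2mm}
Section \ref{sec_pre} collects lemmas on K\"ahler forms and on subvarieties through a very general point.
Theorem \ref{thm_main} is proved in Section \ref{sec_main},
and Theorem \ref{thm_flatness} and the corollaries in Section \ref{sec_hom}.
Subvarieties are closed and irreducible.
A point has degree $1$, and it counts as a polarized manifold of dimension $0$ and volume $1$.
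A statement holds for subvarieties \emph{through a very general point} if it holds for all subvarieties
not contained in some fixed countable union of proper closed subsets.

\section{Preliminaries}\label{sec_pre}

For symplectic manifolds $M,M'$ of the same dimension, we write $M\prec M'$
if every relatively compact open subset of $M$ embeds symplectically into $M'$.
This relation is transitive and is preserved by products.
We write $C\cdot M$ for $M$ with its form multiplied by $C$.
We normalize $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and set
\[
A(a)=\big((0,a)\times\R/\Z,\ d\tau\wedge d\theta\big)\simeq\big(\C^\times,\ a\,dd^c\log(1+|t|^2)\big).
\]
Since $\D(a)\prec A(a)\prec\D(a)$, Guth's theorem can be stated as follows.

\begin{thm}[{\cite[Theorem 1]{Gu}}]\label{thm_Guth}
If $\min_i a_i\leq\min_i b_i$ and $a_1\cdots a_k\leq b_1\cdots b_k$, then
$\prod_iA(a_i)\prec C_k\cdot\prod_iA(b_i)$.
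\end{thm}

We compare K\"ahler forms by a standard gluing argument.

\begin{lem}\label{lem_glue}
Let $(V,\omega)$ be a K\"ahler manifold.
Let $\varphi$ be a smooth function which tends to $-\infty$ at infinity of $V$,
and assume that $\omega+dd^c\varphi$ is K\"ahler.
For each compact set $K\subset V$, there is a K\"ahler form $\omega'$ on $V$
which equals $\omega+dd^c\varphi$ near $K$, equals $\omega$ outside a compact set,
and is symplectomorphic to $\omega$.
In particular, $(V,\omega+dd^c\varphi)\prec(V,\omega)$.
\end{lem}

\begin{proof}
We may assume $\varphi>1$ on $K$.
Take a smooth convex function $\kappa$ with $\kappa(s)=0$ for $s\leq-1$ and $\kappa(s)=s$ for $s\geq1$.
Then $\kappa(\varphi)$ has compact support, and
\[
\omega'=\omega+dd^c\kappa(\varphi)=(1-\kappa')\omega+\kappa'(\omega+dd^c\varphi)+\kappa''\,d\varphi\wedge d^c\varphi
\]
is K\"ahler. Moser's argument applies to the segment from $\omega$ to $\omega'$.
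\end{proof}

\begin{rem}\label{rem_monotone}
Let $L,L'$ and $L-L'$ be ample on $X$, and let $U\subset X$ be nonempty and Zariski open.
Choose an effective $\R$-divisor $D\equiv L-L'$ whose support contains $X\setminus U$,
and put $U'=X\setminus\Supp D$.
On $U'$ we have $\omega_{L'}=\omega_L+dd^c\varphi$, where $\varphi$ has logarithmic poles along $D$.
Hence $(U',\omega_{L'})\prec(U,\omega_L)$.
\end{rem}

In the rest of this section, $(X,L)$ is a $\Q$-polarized manifold of dimension $n\geq1$,
and $m$ is a positive integer such that $mL$ is integral.
The number
\[
\mu=\mu(X,L)=\sup\{\ord_x(s)/m\mid m\geq1,\ 0\neq s\in H^0(X,mL)\}
\]
is finite, positive and independent of the very general point $x$.
It is the first successive minimum of \cite{AI}.
We set $\mu=0$ for a point.
The next lemma is proved by the differentiation method of \cite{EKL,KS}; compare \cite{AI}.

\begin{lem}\label{lem_gap}
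Through a general point of $X$ there is a subvariety $Z$ of some codimension $k\geq1$ such that
$\mu^k\deg_LZ\leq(2n+2)^kL^n$.
\end{lem}

\begin{proof}
We can choose $m$, an affine open set $T\subset X$ with \'etale coordinates,
and a nonzero $s\in H^0(X,mL)\otimes\calo(T)$
vanishing to order at least $m\mu/2$ along the diagonal $\Delta\subset X\times T$.
Put $b=m\mu/(2n+2)$.
For $0\leq i\leq n$, let $Y_i\subsetneq X\times T$ be the common zero set
of the derivatives $\partial^\alpha s$ in the $T$-directions with $|\alpha|\leq ib$.
Then $\Delta\subset Y_n\subset\dots\subset Y_0$.
Choose components $V_i$ of $Y_i$ with $\Delta\subset V_n\subset\dots\subset V_0$.
Their codimensions lie between $1$ and $n$, so $V_i=V_{i+1}$ for some $i$.
Call this variety $V$ and its codimension $k$.

Since $V$ dominates $X$, the $T$-directions span its normal space at a general point.
Hence a section of order $e$ along $V$ has a $T$-derivative of order $e$ which does not vanish identically on $V$.
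As $V\subset Y_{i+1}$, every $\partial^\alpha s$ with $|\alpha|\leq ib$ has order greater than $b$ along $V$.

For general $t\in T$, let $Z$ be a component of the fiber $V_t\subset X$ containing $t$.
Then $Z$ has codimension $k$.
It is a component of the base locus of the linear system spanned by these sections $\partial^\alpha s(\cdot,t)$,
and all members have multiplicity greater than $b$ along $Z$.
We cut $X$ successively by $k$ general members, keeping each time only the components which contain $Z$.
The result is a cycle $eZ$ with $e\geq b^k$ and $e\deg_LZ\leq m^kL^n$.
\end{proof}

Let $Z\subsetneq X$ be a subvariety through a very general point, of dimension $f$ and codimension $k$.
Then there exist a smooth projective morphism $\calf\to B$ to a smooth variety of dimension $k$,
a fiber $F=\calf_o$, and a morphism $p:\calf\to X$ such that
\begin{equation}\label{eq_family}
\text{$p$ maps $F$ birationally onto $Z$ and is \'etale at the generic point of $F$.}
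\end{equation}
Indeed, by Noetherian induction and generic smoothness,
the subvarieties of $X$ form countably many families with simultaneous resolutions,
for each of which the map to $X$ is either not dominant or smooth at the generic point of every fiber.
We discard the families of the first kind and cut down the base of the one containing $Z$.

Let $t=(t_1,\dots,t_k)$ be \'etale coordinates on $B$ centered at $o$,
and give $\Z_{\geq0}^k$ the graded lexicographic order.
For $0\neq s\in H^0(X,mL)$, the lowest term of $p^*s$ along $F$ has the form
$g\,t^u$ with $0\neq g\in H^0(F,mp^*L)$.
Let $\Gamma_m\subset\Z_{\geq0}^k$ be the set of exponents $u$ which occur in this way.

\begin{lem}\label{lem_count}
We have $|u|\leq m\mu$ for $u\in\Gamma_m$, and
\[
\liminf_{m\to\infty}\frac{\#\Gamma_m}{m^k}\geq\frac{f!\,L^n}{n!\,\deg_LZ}.
\]
In particular, $L^n\leq\binom nk\mu^k\deg_LZ$. Taking $Z$ to be a point gives $L^n\leq\mu^n$.
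\end{lem}

\begin{proof}
By \eqref{eq_family}, $|u|$ is the order of $s$ along $Z$.
This is at most $m\mu$ because $Z$ contains a very general point.
The lowest exponent filters $H^0(X,mL)$, and each graded piece injects into $H^0(F,mp^*L)$.
Hence $h^0(X,mL)\leq\#\Gamma_m\cdot h^0(F,mp^*L)$, and asymptotic Riemann--Roch gives the displayed inequality.
The rest follows from $\#\Gamma_m\leq(m\mu)^k/k!+O(m^{k-1})$.
\end{proof}

\section{Proof of Theorem \ref{thm_main}}\label{sec_main}

By a \emph{datum} $(X,L,\omega,U)$ we mean a $\Q$-polarized manifold $(X,L)$,
a K\"ahler form $\omega\in c_1(L)$, and a nonempty Zariski open set $U\subset X$.

We first split off a product of annuli, losing only a bounded factor of volume.
The limit of K\"ahler forms used below is a partial version of the degenerations
to Newton--Okounkov bodies in \cite{Ka,WN}; see \cite{It14} for the algebraic counterpart.

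\begin{prop}\label{prop_split}
Let $(X,L,\omega,U)$ be a datum of dimension $n\geq1$,
and let $\calb\subset X$ be a countable union of proper closed subsets.
There exist a datum $(F,L_F,\omega_F,U_F)$ of dimension $f=n-k<n$,
a morphism $p:F\to X$, and a number $\rho\geq\mu(X,L)$ such that
\begin{enumerate}
\item $p$ is birational onto its image, $p(F)\not\subset\calb$, and $L_F-p^*L$ is nef,
\item $\rho^kL_F^f\geq L^n$,
\item $(U_F,\omega_F)\times A(\rho)^k\prec C_n\cdot(U,\omega)$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a metric on $L$ with curvature $\omega$.
After shrinking $U$, we may assume that $X\setminus U$ is the zero set of a section $s_0\in H^0(X,lL)$.
Put $\psi=\frac1l\log|s_0|^2$, so that $dd^c\psi=-\omega$ on $U$.
Take $Z$ as in Lemma \ref{lem_gap} through a very general point of $U\setminus\calb$,
and take $F\subset\calf$ and $p$ as in \eqref{eq_family}.

\vspace{1mm}
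\emph{Step 1: choice of sections.}
By Lemmas \ref{lem_gap} and \ref{lem_count}, for large $m$ the polytope $\Conv(\Gamma_m/m)$
lies in $[0,\mu]^k$ and has volume at least $C_n^{-1}\mu^k$.
A simplex of maximal volume with vertices in $\Gamma_m/m$ has volume at least $k^{-k}$ times that of this polytope.
Its inradius is therefore bounded below by a dimensional constant times $\mu$.
Hence there are $u_0,\dots,u_k\in\Gamma_m$, $b\in\R^k$ and $\delta=\delta(n)>0$ with
\begin{equation}\label{eq_cube}
b+[0,\delta\mu]^k\subset\operatorname{int}\Conv(u_0/m,\dots,u_k/m).
\end{equation}
Choose $\sigma_i\in H^0(X,mL)$ with lowest term $g_it^{u_i}$, scaled so that $|g_i|\leq1$ on $F$.
Choose $w\in\Z_{>0}^k$ such that $w\cdot u>w\cdot u_i$ whenever $u>u_i$ in our order.
For $\lambda>0$, set
\[
\Psi_\lambda=\frac1m\log\Big(1+\sum_{i=0}^k\lambda^{-2w\cdot u_i}|\sigma_i|^2\Big).
\]
This function is smooth on $X$ and satisfies $\omega+dd^c\Psi_\lambda\geq0$.
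So $\omega_\lambda=2\omega+dd^c\Psi_\lambda$ is K\"ahler.
Since $\omega_\lambda=3\omega+dd^c(\Psi_\lambda+\psi)$ on $U$, Lemma \ref{lem_glue} gives
$(U,\omega_\lambda)\prec(U,3\omega)$.

\vspace{1mm}
\emph{Step 2: the limit $\lambda\to0$.}
Take an affine open set $\mathcal V\subset p^{-1}(U)$ on which $p$ is \'etale,
such that $V=\mathcal V\cap F$ is nonempty, $p|_V$ is injective, and no $g_i$ has a zero on $V$.
Lift the vector fields $\partial/\partial t_1,\dots,\partial/\partial t_k$ to $\mathcal V$.
Their successive flows identify a neighborhood of $V\times\{0\}$ in $V\times\C^k$
locally biholomorphically with a neighborhood of $V$ in $\mathcal V$, compatibly with $t$.
Let $j$ be the composite with $p$.
For each compact $K\subset V$, the map $j$ is an open embedding into $U$ near $K\times\{0\}$.

Put $T=(\C^\times)^k$ and $j_\lambda(z,t)=j(z,\lambda^{w_1}t_1,\dots,\lambda^{w_k}t_k)$.
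On a given relatively compact open subset of $V\times T$, this is an embedding for small $\lambda$.
By the choice of $w$, the functions $j_\lambda^*\Psi_\lambda$ converge in $C^\infty_{\mathrm{loc}}(V\times T)$ to
\[
\Psi_0=\frac1m\log\Big(1+\sum_{i=0}^k|g_i|^2|t^{u_i}|^2\Big).
\]
Let $\alpha=(p|_F)^*\omega$, and use the same letter for its pullback to $V\times\C^k$.
By the homotopy formula, $j^*\omega-\alpha$ has a primitive which vanishes along $t=0$.
Therefore
\[
j_\lambda^*\omega_\lambda=\Omega+d\beta_\lambda,\qquad\text{where }\ \Omega=2\alpha+dd^c\Psi_0
\ \text{ and }\ \beta_\lambda\to0\text{ in }C^\infty_{\mathrm{loc}}.
\]
The form $\Omega$ is the sum of the semipositive forms $\alpha$ and $\alpha+dd^c\Psi_0$.
The kernel of the first consists of the $T$-directions.
The second is positive in these directions, since the $u_i$ affinely span $\R^k$.
So $\Omega$ is K\"ahler.
The Moser vector field of the path $\Omega+s\,d\beta_\lambda$, $0\leq s\leq1$, tends to zero locally uniformly.
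Its flow is thus defined up to time one on any given compact set when $\lambda$ is small.
Together with Step 1, this shows
\begin{equation}\label{eq_limit}
(V\times T,\Omega)\prec(U,3\omega).
\end{equation}

\emph{Step 3: comparison with a product.}
From now on $p$ denotes $p|_F$.
As $p^*L$ is big, we can write $p^*L\sim_\Q H+E$ with $H$ ample, $E\geq0$ and $\Supp E\supset F\setminus V$.
Let $\omega_H\in c_1(H)$ be a K\"ahler form, and set
\[
L_F=p^*L+H,\qquad\omega_F=\alpha+\omega_H,\qquad U_F=F\setminus\Supp E.
\]
Then (1) holds.
On $U_F$ we have $\omega_H=\alpha+dd^c\varphi_E$, where $\varphi_E\to-\infty$ along $E$.
Define
\[
\gamma=\frac1m\sum_{i=0}^k\log|g_i|^2,\qquad
h=\frac1m\max_i\log|t^{u_i}|^2,\qquad
\phi=\sum_{r=1}^k\big(b_r\log|t_r|^2+\delta\mu\log(1+|t_r|^2)\big).
\]
By \eqref{eq_cube}, $\phi-h\to-\infty$ at infinity of $T$.
We have $\Psi_0\geq\gamma+h$ since $|g_i|\leq1$, and also $\Psi_0\geq0$.
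Hence $\Psi_0\geq(\gamma+h)/(k+1)$.
So the function $\Phi=\frac12\varphi_E+(\gamma+\phi)/(k+1)$ satisfies
\[
\Phi-\Psi_0\leq\frac12\varphi_E+\frac{\phi-h}{k+1}\longrightarrow-\infty\quad\text{at infinity of }U_F\times T.
\]
Since $dd^c\gamma=-(k+1)\alpha$ on $U_F$, we get
\[
\Omega+dd^c(\Phi-\Psi_0)=\frac12\omega_F+\frac{dd^c\phi}{k+1}.
\]
Lemma \ref{lem_glue} and \eqref{eq_limit} now give
$(U_F,\frac12\omega_F)\times A\big(\delta\mu/(k+1)\big)^k\prec(U,3\omega)$.
Multiply all forms by a large dimensional constant and shrink $U_F$ as in Remark \ref{rem_monotone}.
This proves (3) with $\rho=2^n\mu$.
Finally, (2) follows from Lemma \ref{lem_count}, because $L_F^f\geq\deg_LZ$.
\end{proof}

\begin{cor}\label{cor_split}
In the setting of Proposition \ref{prop_split}, assume $L^n\geq v\geq1$.
Then there are a datum $(F,L_F,\omega_F,U_F)$ of dimension $f<n$ and a morphism $p:F\to X$
satisfying Proposition \ref{prop_split} {\rm(1)}, such that $\mu(F,L_F)<1$ and
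\[
(U_F,\omega_F)\times A(v/L_F^f)\times A(1)^{n-f-1}\prec C_n\cdot(U,\omega).
\]
\end{cor}

\begin{proof}
We have $\mu(X,L)\geq1$ by Lemma \ref{lem_count}.
Apply Proposition \ref{prop_split} repeatedly as long as $\mu\geq1$.
At each step, avoid the preimage of $\calb$ and the locus where the map to $X$ is not an isomorphism onto its image.
After at most $n$ steps we reach a datum with $\mu(F,L_F)<1$ and
\[
(U_F,\omega_F)\times\prod_{i=1}^{n-f}A(\rho_i)\prec C_n\cdot(U,\omega),\qquad
\rho_i\geq1,\qquad\prod_i\rho_i\geq v/L_F^f.
\]
It remains to apply Theorem \ref{thm_Guth} to the annuli.
\end{proof}

Next we change the complex structure on $F\times A(R)$.
Let $(F,L,\omega,U)$ be a datum, let $R>0$ be rational, and let $\call\in\Pic^0(F)$ carry a flat metric.
Let $\pi:Y\to F$ be the $\PP^1$-bundle which compactifies the total space of $\call$,
with zero section $D_0$ and section at infinity $D_\infty$.
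The form $\eta=dd^c\log(1+|y|^2)$, $y\in\call$, extends smoothly to $Y$.
In local flat trivializations it is the Fubini--Study form of the fiber.
Its class is $\xi\equiv D_0\equiv D_\infty$, and $\xi^2\equiv0$.
Hence
\[
L_Y=\pi^*L+R\xi
\]
is ample, with K\"ahler form $\omega_Y=\pi^*\omega+R\eta$.

\begin{lem}\label{lem_untwist}
There is a nonempty Zariski open set $U_Y\subset Y$ with
$(U_Y,\omega_Y)\prec(U,2\omega)\times A(R)$.
\end{lem}

\begin{proof}
Shrink $U$ and take $\psi$ as in the proof of Proposition \ref{prop_split}, with $\psi\leq-1$.
Put $r=\log(-\psi)$. On $U$ we have
\[
\hat\omega=2\omega-dd^cr=(2+\psi^{-1})\,\omega+dr\wedge d^cr\geq\omega+dr\wedge d^cr.
\]
Since $r$ is proper, $\hat\omega$ is a complete K\"ahler metric.
By Lemma \ref{lem_glue}, $(U,\hat\omega)\prec(U,2\omega)$.

Let $K\subset U$ be compact.
We have $\omega=\hat\omega+dd^c(\psi+r)$ and $\psi+r\to-\infty$.
So Lemma \ref{lem_glue} gives a K\"ahler form $\omega'$ on $U$, symplectomorphic to $\hat\omega$,
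which equals $\omega$ near $K$ and equals $\hat\omega$ outside a compact set.
Set $U_Y=\pi^{-1}(U)\setminus(D_0\cup D_\infty)$.
It suffices to show that $(U_Y,\pi^*\omega'+R\eta)$ is symplectomorphic to $(U,\omega')\times A(R)$.

In a smooth unitary trivialization of $\call$, the flat connection is given by a closed real $1$-form $a$ on $F$.
With $\tau=R|y|^2/(1+|y|^2)$, we have
\[
U_Y=U\times(0,R)\times\R/\Z,\qquad R\eta=d\tau\wedge(d\theta+a).
\]
Define a vector field $\zeta$ on $U$ by $\iota_\zeta\omega'=-a$.
The form $a$ is bounded with respect to $\omega$, hence with respect to the complete metric $\omega'$.
So the flow $\phi_\tau$ of $\zeta$ exists for all time.
It preserves $\omega'$ and $a$, since $da=0$ and $a(\zeta)=0$.
The diffeomorphism $(x,\tau,\theta)\mapsto(\phi_\tau(x),\tau,\theta)$
pulls $\omega'$ back to $\omega'-d\tau\wedge a$ and preserves $d\tau\wedge(d\theta+a)$.
Thus it pulls $\pi^*\omega'+R\eta$ back to $\omega'+d\tau\wedge d\theta$.
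\end{proof}

We call a $\Q$-polarized manifold \emph{admissible} if every regular subvariety through a very general point
has degree at least $1$.
Under Proposition \ref{prop_split} (1), admissibility passes from $(X,L)$ to $(F,L_F)$.
The next lemma says that a very general twist removes the small divisors $F\times\{\mathrm{pt}\}$ of $F\times\PP^1$.

\begin{lem}\label{lem_twist}
Assume that $(F,L)$ is admissible of dimension $f\geq1$, that $\mu=\mu(F,L)<1$, and that $RL^f\geq1$.
For a suitable $\call\in\Pic^0(F)$, the pair $(Y,L_Y)$ is admissible,
and every prime divisor through a very general point of $Y$ has degree greater than $1$.
\end{lem}

\begin{proof}
By Lemma \ref{lem_count}, $L^f\leq\mu^f<1$.
Hence $R>1$, and $F$ is irregular by admissibility.
Let $\calb\subset F$ be a countable union of proper closed subsets such that
the inequalities in the definition of admissibility and in Lemma \ref{lem_count}
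hold for subvarieties not contained in $\calb$.
The prime divisors contained in $\calb$ generate a countable subgroup $\Lambda\subset\Pic(F)$.
Since $\Pic^0(F)$ is a nonzero abelian variety,
we can choose $\call$ with $\call^{\otimes e}\notin\Lambda$ for all $e\geq1$.

Let $Z\not\subset\pi^{-1}(\calb)$ be a regular subvariety of dimension $d$.
Then $\pi(Z)$ is regular, so $\deg_L\pi(Z)\geq1$.
If $\dim\pi(Z)=d$, then $\deg_{L_Y}Z\geq\deg_L\pi(Z)$.
Otherwise $Z=\pi^{-1}(\pi(Z))$ and $\deg_{L_Y}Z=dR\deg_L\pi(Z)$.
Thus $(Y,L_Y)$ is admissible.

Let $G$ be a prime divisor not contained in $\pi^{-1}(\calb)\cup D_0\cup D_\infty$.
Regard $G|_{D_0}$ and $G|_{D_\infty}$ as effective divisors on $F$.
We claim that one of them has a component $W\not\subset\calb$.
If $G$ does not dominate $F$, take $W=\pi(G)$.
If $G$ has degree $e\geq1$ over $F$, the difference of the two divisors has class $\call^{\otimes\pm e}\notin\Lambda$,
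and the claim follows again.
Lemma \ref{lem_count} with $k=1$ now gives
\[
\deg_{L_Y}G\geq fR\,(\xi\cdot\pi^*L^{f-1}\cdot G)\geq fR\deg_LW\geq RL^f/\mu>1.\qedhere
\]
\end{proof}

We now alternate splitting and twisting.

\begin{claim}\label{claim_ind}
Let $(F,L,\omega,U)$ be an admissible datum of dimension $f$ with $\mu(F,L)<1$, and let $v\geq1$ be rational. Then
\[
A(1)^f\times A(v)\prec C_f\cdot\big((U,\omega)\times A(v/L^f)\big).
\]
\end{claim}

\begin{proof}
We use induction on $f$, the case $f=0$ being trivial.
For $f\geq1$, put $R=v/L^f$, and take $Y$ and $U_Y$ as in Lemmas \ref{lem_twist} and \ref{lem_untwist}.
Since $L_Y^{f+1}=(f+1)v\geq v$, Corollary \ref{cor_split} applies to $Y$.
It gives an admissible datum $(F',L',\omega',U')$ of dimension $f'\leq f$ with $\mu(F',L')<1$ and
\begin{equation}\label{eq_ind}
(U',\omega')\times A(v/L'^{f'})\times A(1)^{f-f'}\prec C\cdot(U_Y,\omega_Y)
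\prec2C\cdot\big((U,\omega)\times A(R)\big),
\end{equation}
where $C$ depends only on $f$.
If $f'=f$, the image of $F'$ would be a prime divisor through a very general point of $Y$
of degree at most $L'^f\leq\mu(F',L')^f<1$.
This contradicts Lemma \ref{lem_twist}.
Hence $f'<f$, and the claim follows from \eqref{eq_ind} and the induction hypothesis for $F'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
The first statement follows from the second by taking all $a_i$ equal to $\min\{c,(L^n)^{1/n}\}$.
For the second, we may replace $c$ by $\min_ia_i$ and rescale, so that $c=\min_ia_i=1$.
Choose a $\Q$-divisor $L'$ such that $L'-L$ and $2L-L'$ are ample.
The hypotheses hold for $L'$, so by Remark \ref{rem_monotone} we may assume that $L$ is a $\Q$-divisor.

Now $(X,L)$ is admissible and $v=L^n\geq1$.
Theorem \ref{thm_Guth}, Claim \ref{claim_ind} and Corollary \ref{cor_split} give, in this order,
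\begin{align*}
\prod_i\D(2a_i)&\prec C\cdot\big(A(1)^{n-1}\times A(v)\big)\\
&\prec C'\cdot\big((U_F,\omega_F)\times A(v/L_F^f)\times A(1)^{n-f-1}\big)\prec C''\cdot(U,\omega_L)
\end{align*}
with constants depending only on $n$.
The polydisc $\prod_i\D(a_i)$ is relatively compact in the left-hand side.
\end{proof}

\section{Almost homogeneous manifolds}\label{sec_hom}

We deduce Theorem \ref{thm_flatness} from the following special case of Birkar's effective birationality theorem.
See \cite[Theorem 1.1]{Bk} and the more general form stated immediately after it.

\begin{thm}[\cite{Bk}]\label{thm_Birkar}
For each $n$ there is a positive integer $m_n$ with the following property.
Let $X$ be a smooth projective variety of dimension $n$.
Let $M=E+\Delta$ be a nef and big $\R$-divisor, where $E$ is integral and pseudo-effective,
and $\Delta\geq0$ has all nonzero coefficients at least $1$.
If $M-K_X$ is pseudo-effective, then $|m_nM|$ defines a birational map.
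\end{thm}

For a positive integer $N$, we consider the following condition on $X$.
\begin{itemize}
\item[$(*)_N$] There are effective integral divisors $D_1,\dots,D_r$ spanning $N^1(X)_\R$
such that $-NK_X-\sum_iD_i$ is pseudo-effective.
\end{itemize}
For instance, a toric manifold satisfies $(*)_1$.

\begin{prop}\label{prop_flat}
If an $\R$-polarized manifold $(X,L)$ of dimension $n\geq1$ satisfies $(*)_N$, then
$\ell(X,L)\leq4nNm_n\,\ep(X,L)$.
\end{prop}

\begin{proof}
By homogeneity, it suffices to show that $\ell(X,L)\geq2n$ implies $\ep(X,L)\geq1/(2Nm_n)$.

First, $K_X+L$ is pseudo-effective.
Otherwise, by \cite{BDPP}, $X$ is covered by curves $\Gamma$ with $(-K_X\cdot\Gamma)>(L\cdot\Gamma)$.
By \cite[Theorem 5]{MM}, through each point of $\Gamma$ there is then a rational curve of degree at most
$2n(L\cdot\Gamma)/(-K_X\cdot\Gamma)<2n$, a contradiction.

Write $2NL\equiv\sum_ib_iD_i$, let $\{b_i\}$ be the fractional part of $b_i$, and put
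\[
E=\sum_i(\lfloor b_i\rfloor-1)D_i,\qquad\Delta=\sum_i(1+\{b_i\})D_i.
\]
Then $M=E+\Delta$ is ample, $M-K_X$ is pseudo-effective, and so is
\[
E\equiv2N(K_X+L)+2\Big(-NK_X-\sum_iD_i\Big)+\sum_i(1-\{b_i\})D_i.
\]
By Theorem \ref{thm_Birkar}, $|m_nM|$ defines an embedding near a general point $x$.
For every curve $\Gamma\ni x$, some member of $|m_nM|$ therefore has multiplicity at least $1$ at $x$ and does not contain $\Gamma$.
Hence $2Nm_n(L\cdot\Gamma)\geq\mult_x\Gamma$.
\end{proof}

In a fixed dimension $n\geq2$, neither the almost homogeneous manifolds nor the groups acting on them are bounded.
Nevertheless, $N$ can be chosen uniformly.

\begin{lem}\label{lem_group}
There is $N=N(n)$ such that $(*)_N$ holds for every smooth projective $X$ of dimension $n$
which is almost homogeneous under a linear algebraic group.
\end{lem}

\begin{proof}
Let the connected linear group $G$ act faithfully, with dense orbit $G/H$.
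Let $\mathfrak r$ be the radical of $\mathfrak g$, and let $S$ be the adjoint group of $\mathfrak s=\mathfrak g/\mathfrak r$.
A maximal torus of $G$ acts faithfully on $X$, so $\mathfrak s$ has rank at most $n$.
Thus there are only finitely many possibilities for $\mathfrak s$.

Let $\bar H\subset S$ be the image of $H$, with Lie algebra $\bar{\mathfrak h}$.
Let $Q$ be the identity component of the normalizer of $\bar{\mathfrak h}$ in $S$.
Take a composition series $0=W_0\subset W_1\subset\dots\subset W_r=\mathfrak s$ for the group $Q\bar H$.

\vspace{1mm}
\emph{Step 1.}
We show that the characters $\det W_j$ and the characters of $G$ span the character group of $H$ over $\Q$.
Let $T$ be the identity component of the center of a Levi subgroup of $H$.
A character of $H$ which is trivial on $T$ has finite order.
So it suffices to show that a one-parameter subgroup $\lambda$ of $T$ is trivial if it is killed by all the above characters.

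The group $\bar H^0$ is normal in $Q\bar H$, so its unipotent radical $R_u$ acts trivially on each $W_j/W_{j-1}$.
The image of $\lambda$ lies in the central torus of $\bar H^0/R_u$ and is fixed by conjugation by $\bar H$.
It is also fixed by the connected group $Q$, by the rigidity of tori.
By Schur's lemma, $\lambda$ acts on $W_j/W_{j-1}$ by scalars.
These are trivial because the determinant is.
Hence $\lambda$ acts trivially on $\mathfrak s$ and lies in the radical of $G$.
A one-parameter subgroup of the radical which is killed by all characters of $G$ is trivial.

\vspace{1mm}
\emph{Step 2.}
Consider the maps from $G/H$ to Grassmannians of $\mathfrak s$ given by
\[
\phi_0(gH)=g\bar{\mathfrak h},\qquad\phi_j(gH)=gW_j\quad(1\leq j\leq r).
\]
Let $D_j$ be the closure in $X$ of the pullback by $\phi_j$ of a general Pl\"ucker hyperplane section.
Let $\partial$ be the sum of the prime divisors in $X\setminus(G/H)$.
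By \cite{KKV}, $\Pic(G/H)_\Q$ is the quotient of the rational character group of $H$ by the image of that of $G$.
So by Step 1, the divisors $D_1,\dots,D_r$ and the components of $\partial$ span $N^1(X)_\R$.

Let $Y$ be the closure of the image of $(\phi_0,\dots,\phi_r)$, let $d=\dim Y$,
and let $P_j$ be the Pl\"ucker classes on $Y$.
Suppose $d\geq1$.
Since $Q$ fixes each $W_j$, the projection of $Y$ to the first Grassmannian is generically finite onto its image.
Hence $P_0^d\geq1$.
The variety $Y$ is an $S$-orbit closure in one of finitely many products of Grassmannians,
so its degree is bounded in terms of $n$.
By Siu's inequality \cite[Theorem 2.2.15]{La}, $N'P_0-\sum_{j\geq1}P_j$ is big for some $N'=N'(n)$.
We pull this class back to a resolution of $X\dashrightarrow Y$ and push it forward to $X$.
It follows that $N'D_0-\sum_{j\geq1}D_j$ is pseudo-effective.
This also holds when $d=0$, since then all $D_j$ are zero.

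\vspace{1mm}
\emph{Step 3.}
Regard elements of $\mathfrak g$ as vector fields on $X$.
Choose $\zeta_1,\dots,\zeta_e\in\mathfrak r$ which form a basis of $\mathfrak r\cdot x$ at a general point $x$.
Since $T_xX/(\mathfrak r\cdot x)=\mathfrak s/\phi_0(x)$, the sections
\[
\zeta_1\wedge\dots\wedge\zeta_e\wedge\beta\in H^0(X,-K_X),\qquad\beta\in\textstyle\bigwedge^{n-e}\mathfrak g,
\]
define the rational map $\phi_0$ followed by the Pl\"ucker embedding.
Hence $-K_X-D_0$ is linearly equivalent to an effective divisor.
So is $-K_X-\partial$, because all vector fields from $\mathfrak g$ are tangent to $\partial$.
Therefore $-(N'+1)K_X-\partial-\sum_{j\geq1}D_j$ is pseudo-effective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_flatness}]
The last two inequalities are \cite{MP} and \eqref{eq_upper}.
By Proposition \ref{prop_flat} and Lemma \ref{lem_group}, it remains to check that Fano manifolds of dimension $n$
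satisfy $(*)_N$ with a uniform $N$.
Each of them has very ample divisors $D_i$ spanning $H^2(X,\R)$, with $-NK_X-\sum_iD_i$ ample for some $N$.
These divisors deform with $X$ by Kodaira vanishing.
So in any smooth family the same $N$ works over a Zariski neighborhood.
We conclude by the boundedness of Fano manifolds \cite{KMM}.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor_formula} and \ref{cor_squeezing}]
Put $\ell=\ell(X,L)$.
We first show that
\begin{equation}\label{eq_regular}
\deg_LZ\geq(\ell/C_n)^{\dim Z}
\end{equation}
for every positive-dimensional regular subvariety $Z$ through a very general point.
If $\ell=\infty$, this means that there is no such $Z$.

The Albanese map contracts $Z$.
If the general fiber has dimension at most one, then $Z$ is a rational curve and \eqref{eq_regular} is clear.
In the other cases, suppose that \eqref{eq_regular} fails.
The Hilbert scheme has countably many components,
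so the contracted subvarieties violating \eqref{eq_regular} cover a dense open subset of $X$.
One of them, say $Z$, then passes through a very general point of a component $F$ of a very general fiber, and $Z\subset F$.
But Theorem \ref{thm_flatness} gives
\[
(\deg_LZ)^{1/\dim Z}\geq\ep(F,L|_F)\geq\ell(F,L|_F)/C_n\geq\ell/C_n,
\]
a contradiction. Now \eqref{eq_formula} follows from Theorem \ref{thm_main} and \eqref{eq_upper}.

Let $X$ be almost homogeneous with dense orbit $G/H$,
and let $G_{\mathrm{aff}}$ be the largest connected linear normal subgroup of $G$.
By Chevalley's theorem, $G/G_{\mathrm{aff}}H$ is an abelian variety,
so the projection from $G/H$ to it factors through the Albanese map of $X$.
On the other hand, the $G_{\mathrm{aff}}$-orbits are unirational and hence are contracted by the Albanese map.
Thus a general fiber has a dense $G_{\mathrm{aff}}$-orbit.
This completes the proof of Corollary \ref{cor_formula}.

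For Corollary \ref{cor_squeezing}, polarize $X\times\PP^1$ so that the second factor has area $R$.
A regular subvariety $Z$ through a very general point has regular image in $X$.
As in the proof of Lemma \ref{lem_twist}, \eqref{eq_regular} gives $\deg Z\geq\min\{R,\ell/C_n\}^{\dim Z}$.
Apply Theorem \ref{thm_main} to $U=X\times\C\simeq X\times\D(R)$, apply \eqref{eq_upper} to $X\times\PP^1$,
and let $R\to\infty$.
\end{proof}

\begin{ex}
Let $X\to B$ be a fibration over a projective manifold of maximal Albanese dimension,
whose general fiber is a polarized toric manifold with moment polytope $P$.
Rational curves through a very general point lie in the fibers, so $\ell(X,L)=\wid(P)$.
Hence $w_G(X,\omega_L)$ equals $\min\{\wid(P),(L^n)^{1/n}\}$ up to the factor $C_n$,
however small $L$ is in the direction of $B$.
\end{ex}

\begin{ex}
Let $(B_1,L_1)$ and $(B_2,L_2)$ be polarized abelian varieties of dimensions $b_1\geq2$ and $b_2\geq1$.
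Let $X\subset B_1\times B_2$ be a smooth ample divisor, so that $X$ is of general type of dimension $n=b_1+b_2-1$.
Polarize it by $L_1+tL_2$.
As $t\to\infty$, the fibers of $X\to B_2$ keep the Seshadri constant bounded.
By Corollary \ref{cor_formula}, the Gromov width grows like $t^{b_2/n}$.
\end{ex}

\end{document}
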